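\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{ex}[subsubsection]{Example}
\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\U}{\mathrm U}
\newcommand{\bU}{\mathbf U}
\newcommand{\bH}{\mathbf H}
\newcommand{\bP}{\mathbf P}
\newcommand{\cH}{\mathcal H}
\newcommand{\IO}{I_{\mathrm O}}
\newcommand{\IS}{I_{\mathrm{Sp}}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tw}{\mathrm{tw}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
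\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rk}{rk}

\title[Symmetric pairs and nilpotent varieties]{Symmetric pairs of Kac-Moody algebras\\ and\\ nilpotent varieties of classical type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\theta$ be an involution of a symmetric Kac-Moody algebra that preserves the standard Borel subalgebra. Under a parity condition on the Dynkin graph, we show that a central extension of the fixed-point subalgebra acts on the primitive Lagrangian cycles of an orthosymplectic quiver. We decompose this representation into explicit integrable irreducible modules. The symmetric pair need not be quasi-split or of finite type. As consequences, we count the Lagrangian components of the nilpotent varieties involved, and we realize a faithful family of irreducible modules for every symmetric pair of type $ADE$ other than $(\mathfrak{sl}_{2n+1},\mathfrak{so}_{2n+1})$.
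\end{abstract}

\maketitle

\section*{Introduction}

Lagrangian cycles on quiver varieties carry the integrable highest weight modules of every symmetric Kac-Moody algebra $\g$~\cite{N98}. There is a counterpart for the negative half of $\U(\g)$, in which no stability condition is imposed and Lusztig's nilpotent varieties are used~\cite{Lu91,KS97}.

Y.~Li~\cite{Li19} proposed to extend this theory from $\g$ to the fixed-point subalgebra $\fk$ of an involution. The geometry is to come from fixed loci of symplectic involutions, called $\sigma$-quiver varieties. In~\cite{Li20} he realized $\U(\fk)$ and its rational modules for the quasi-split pair of type AIII. Later work has produced actions of twisted Yangians and affine $\imath$quantum groups in that setting~\cite{DM19,SY26,LSX26}, and has identified the twisted Yangians of other $\sigma$-quiver varieties~\cite{N25}. These constructions use smooth varieties, whose definition involves the longest element of the Weyl group, and they lead to quasi-split pairs of finite type. Nakajima~\cite[\S1]{N25} points to singular $\sigma$-quiver varieties as an important open problem and as the source of further symmetric pairs.

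This article gives a Lagrangian construction in the singular setting. We drop the stability condition and consider the null cone $\Lambda$ in the zero fiber of the moment map of a framed quiver with orthogonal, symplectic and general linear gauge groups. Let $\bH$ be the space of Lagrangian cycles in $\Lambda$, summed over a parity class of dimension vectors, and let $\bP\subseteq\bH$ consist of the cycles whose specializations to all proper Levi subgroups vanish. The parities determine an involution $\theta$ of $\g$. We prove that a central extension of $\fk=\g^\theta$ acts on $\bP$, and that $\bH$ is induced from $\bP$ (Theorem~\ref{A}). We then determine $\bP$ completely, as a direct sum of integrable irreducible highest weight modules (Theorem~\ref{B}). In finite type the extension is not needed, and we obtain all irreducible modules with highest weight in one coset of the weight lattice of $\g$ (Theorem~\ref{F}).

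Three points need new arguments. The first is the definition of the raising operators. Without stability the Hecke correspondences are proper in only one direction, and $\fk$ may have infinitely many simple roots, including imaginary ones. We obtain all raising operators at once from the subleading term of a Gysin map. The second is the verification of their relations, which comes from the residue theorem on a plane of cocharacters. The third is the decomposition. The usual crystal argument fails, since a Lagrangian component need not arise from a smaller one. We account for the extra components by reflections that change the involution.

Several ingredients are due to others. Hall modules for classical groups were introduced by Young~\cite{Y20}. DeHority and Latyntsev~\cite{DL25} constructed their vertex coactions, following Bu~\cite{Bu23}, and proved a compatibility of which our Lemma~\ref{Mackey} is a version. Theorem~\ref{A}(a) is known~\cite{H24b}, and Theorem~\ref{A}(b) is a top-degree relative of the integrality theorems of~\cite{H24a,BDIKP}. We rely on a purity theorem of Hennecart~\cite{H24a}. The idea of reading off a Lie algebra from a $1/u$ term comes from~\cite{MO19}, and Lemma~\ref{div} uses a topological form of the square root Euler class of~\cite{OT23}. To our knowledge, the action of $\fk$ and the decomposition are new.

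Our hypotheses are condition (A) below and that $\theta$ preserves the Borel subalgebra. The second is no restriction in finite type, but it excludes the Chevalley involution in infinite type. We construct modules, and do not study the convolution algebras of Steinberg varieties.

\tableofcontents

\section{Symmetric pairs of Kac-Moody type}

We describe the fixed-point subalgebras in this section, together with the facts on their modules that are used later.

\subsection{Presentation}\label{Pre}

Let $\Gamma$ be a finite graph without loops, with vertex set $I$ and $m_{ij}$ edges between $i$ and $j$. Let $C$ be its Cartan matrix and $(\ ,\ )$ the associated form on $\Z^I=\bigoplus\Z\alpha_i$. Let $\g=\n\oplus\h\oplus\n^+$ be the derived Kac-Moody algebra over $\C$, with $f_i\in\n$, $h_i\in \h$, $e_i\in\n^+$, and with the invariant form for which $(e_i,f_i)=1$. Elements of the root space of $-\gamma$ are said to have degree $\gamma$.

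Fix an involution $a$ of $I$, possibly trivial, with $m_{ai,aj}=m_{ij}$. We assume throughout:
\begin{itemize}
\item[(A)] No edge joins $i$ and $ai$. The fixed vertices are partitioned into two sets $\IO$ and $\IS$, neither of which contains two adjacent vertices.
\end{itemize}
Put $\ve_i=1$ for $i\in\IS$ and $\ve_i=0$ otherwise. Put
\[
d_i=\tfrac12+\tfrac14(\alpha_i,\alpha_{ai})-\ve_i ,
\]
so that $d_i$ is $1$ on $\IO$, $0$ on $\IS$ and $\frac12$ elsewhere.

Let $\sigma\in\{\pm1\}^I$ satisfy $\sigma_i=1$ whenever $ai\ne i$. Define an involution $\theta=\theta_\sigma$ by
\[
f_i\mapsto-\sigma_if_{ai},\qquad e_i\mapsto-\sigma_ie_{ai},\qquad h_i\mapsto h_{ai}.
\]
A fixed vertex is \emph{noncompact} if $\sigma_i=1$, and \emph{compact} otherwise. In type $ADE$ every involution is conjugate to one of this form, and (A) excludes only $(\mathfrak{sl}_{2n+1},\mathfrak{so}_{2n+1})$.

Write $\fk=\g^\theta$ and $\n=\n^\theta\oplus\p$, where $\theta=-1$ on $\p$. Both summands are graded by $\bar\gamma=(\gamma+a\gamma)/2$. The contravariant Hermitian form is positive definite on $\n$~\cite[11.7]{K90}. Choose an orthonormal homogeneous basis $(x_p)_{p\in\Pi}$ of the orthogonal complement of $[\n^\theta,\n^\theta]$ in $\n^\theta$. Let $\gamma_p$ be the degree of $x_p$, and let $y_p$ be its image under the antilinear anti-involution $f_i\leftrightarrow e_i$. Then
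\begin{equation}\label{orth}
(y_p,x_q)=\delta_{pq},\qquad (y_p,[\n^\theta,\n^\theta])=0=([\n^{+,\theta},\n^{+,\theta}],x_q).
\end{equation}
Put $b_{pq}=(\gamma_p,\gamma_q)$. Call $p$ \emph{real} if $b_{pp}>0$, and \emph{imaginary} otherwise.

We use the following result of Borcherds~\cite{B88,B91}; see also~\cite[11.13]{K90}. We have $b_{pq}\le0$ for $p\ne q$, and $2b_{pq}/b_{pp}\in\Z$ for real $p$. Let $\hat\fk$ be the Lie algebra generated by $x_p,y_p,h_p$ with the relations
\begin{gather*}
[h_p,h_q]=0,\quad [h_p,x_q]=-b_{pq}x_q,\quad [h_p,y_q]=b_{pq}y_q,\quad [y_p,x_q]=\delta_{pq}h_p,\\
(\ad x_p)^{1-2b_{pq}/b_{pp}}x_q=0\ \ (p\text{ real},\ p\ne q),\qquad [x_p,x_q]=0\ \ (b_{pq}=0),
\end{gather*}
and the last two relations for the $y_p$. Then $\hat\fk$ maps to $\fk$ with central kernel. The map is an isomorphism on the two nilpotent parts, and its image together with $\h^\theta$ spans $\fk$.

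\subsection{Integrable modules}

We call a $\hat\fk$-module \emph{integrable} if $x_p$ and $y_p$ act locally nilpotently for all real $p$. The next lemma is standard.

\begin{lem}\label{irr}
An integrable highest weight module whose highest weight $\lambda$ satisfies $\lambda(h_p)>0$ for all imaginary $p$ is irreducible.
\end{lem}

\begin{proof}
It suffices to treat the largest integrable quotient of the Verma module, which is graded by $\mathbb N\Pi$. By the Casimir operator, a singular vector of degree $(k_p)$ satisfies
\[
\textstyle\sum_pk_p\big(2\lambda(h_p)+b_{pp}-\sum_qb_{pq}k_q\big)=0.
\]
Each term with $k_p>0$ is positive. For real $p$ this follows from $\mathfrak{sl}_2$-theory, and for imaginary $p$ from $b_{pp}-\sum_qb_{pq}k_q\ge0$. So all $k_p$ vanish.
\end{proof}

\subsection{The cobracket}\label{cob}

Let $\tilde\n$ be the free Lie algebra on the $f_i$. Let $\delta:\tilde\n\to\tilde\n\otimes\tilde\n$ be the standard cobracket with its Cartan terms removed. It is skew, $\delta(f_i)=0$, and for $x,x'$ of degrees $\gamma,\gamma'$,
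\begin{equation}\label{delta}
\delta([x,x'])=x\cdot\delta(x')-x'\cdot\delta(x)-(\gamma,\gamma')(x\otimes x'-x'\otimes x).
\end{equation}
The map $\delta$ descends to $\n$, where $(\delta(x),y\otimes y')=(x,[y',y])$. Two further properties follow from (\ref{delta}) by induction. If $\hgt\gamma\ge2$, the component of $\delta(x)$ in $f_i\otimes\tilde\n$ is $f_i\otimes[e_i,x]$. Multiplication in the enveloping algebra sends $\delta(x)$ to $(\hgt\gamma-\frac12(\gamma,\gamma))x$.

\section{Nilpotent varieties of classical type}

In this section we introduce the varieties, and the induction and restriction maps between their homology groups. Coefficients are complex.

\subsection{The varieties $\Lambda(v)$}

A \emph{formed space} is an $I$-graded vector space $V$ with identifications $V_{ai}=V_i^*$, given by a symmetric form for $i\in\IO$ and by a symplectic form for $i\in\IS$. Fix a space $W$ of the same kind, with the roles of $\IO$ and $\IS$ exchanged. Write $v,w$ for the dimension vectors. The isometry group $G=G(v)$ of $V$ is a product of orthogonal, symplectic and general linear groups.

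Let $M=M(v)$ be the direct sum of the following symplectic representations of $G$:
\begin{itemize}
\item $(V_i\otimes V_j)^{m_{ij}}$ for $i\in\IO$, $j\in\IS$, and $V_i\otimes W_i$ for each fixed $i$;
\item $T^*\Hom(V_i,V_j)^{m_{ij}}$ for one representative of each remaining $a$-orbit of adjacent pairs $\{i,j\}$, and $T^*\Hom(W_i,V_i)$ for one $i$ in each orbit of size two.
\end{itemize}
This is the fixed locus of a symplectic involution on Nakajima's space of framed representations. We put
\[
S_i=W_i\oplus\textstyle\bigoplus_jV_j^{m_{ij}},\qquad n_i=\dim S_i .
\]
A point $x\in M$ has components $x_i:V_i\to S_i$ and $x_i^*:S_i\to V_i$, which are adjoint if $i$ is fixed. The moment map $\mu$ has components $x_i^*x_i$, up to sign conventions. Define
\[
\Lambda=\Lambda(v)=\{x\in\mu^{-1}(0)\mid 0\in\overline{Gx}\}.
\]
For a cocharacter $\nu$, let $M^{>0}$ be the sum of its positive weight spaces. By the Hilbert-Mumford criterion, $\Lambda$ is a finite union of sets $G\cdot(M^{>0}\cap\mu^{-1}(0))$. Since $M^{>0}$ is isotropic, so is $\Lambda$. It need not be equidimensional.

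A \emph{datum} is a pair $\xi=(v,\chi)$, where $v\in\Z^I$ is $a$-invariant and even on $\IS$, and $\chi\in(\Z/2)^{\IO}$. Put $\mathcal L=\bigotimes_{i\in\IO}(\det V_i)^{\chi_i}$ and
\[
\bH(\xi)=\big(\mathrm{span}\{\text{Lagrangian components of }\Lambda(v)\}\otimes\mathcal L\big)^G .
\]
We set $\bH(\xi)=0$ if $v$ has a negative entry. Two data lie in the same \emph{class} $\Xi$ if they have the same $\chi$ and their $v_i$ have the same parity at all fixed vertices. We write $\bH_\Xi=\bigoplus_{\xi\in\Xi}\bH(\xi)$. The signs
\[
\sigma_i=(-1)^{\chi_i}\quad(i\in\IO),\qquad \sigma_i=(-1)^{n_i}\quad(i\in\IS)
\]
are constant on a class, and so attach an involution $\theta$ to it. Every $\sigma$ occurs for suitable $w$ and $\Xi$.

\subsection{Borel-Moore homology}

The definition of $\Lambda$ makes sense for any symplectic representation $M$ of a reductive group $G$. Let $\C^*$ scale $M$, and let $\hbar$ be the weight of the symplectic form. Put
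\[
\cH^k(G,M)=H^{\dim M+2k}_{G\times\C^*,\,\Lambda}(M,\mathcal L).
\]
This is cohomology with supports in $\Lambda$, or equivalently equivariant Borel-Moore homology of $\Lambda$. It vanishes for $k<0$, and $\cH^0$ is the space of invariant Lagrangian cycles.

\begin{lem}\label{pure}
Multiplication by $\hbar$ is injective on $\cH^*(G,M)$.
\end{lem}

\begin{proof}
We may assume $G$ connected. Hennecart~\cite{H24a} proves that the direct image of the dualizing complex under $[\mu^{-1}(0)/G]\to\mu^{-1}(0)/\!\!/G$ is a pure complex of mixed Hodge modules. Scaling contracts the target to the image of $0$, so the costalk at this point is pure. This costalk is the $G$-equivariant Borel-Moore homology of $\Lambda$. The spectral sequence for $\C^*$-equivariance therefore degenerates, and $\cH^*$ is free over $\C[\hbar]$.
\end{proof}

\subsection{Induction and restriction}

Choose a maximal torus $T\subseteq G$. Choose Lagrangian splittings $V_j=V_j^+\oplus V_j^-$ and $W_i=W_i^+\oplus W_i^-$ of the symplectic spaces, the first $T$-stable. Let $M^{1/2}\subseteq M$ be the Lagrangian subspace obtained by replacing each symplectic tensor factor by its positive half, and each $T^*\Hom$ by $\Hom$. It is stable under the subgroup $G^+$ that preserves the splittings.

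Let $\nu$ be a cocharacter of $T$, with centralizer $G^\nu$, parabolic $Q_\nu$ and nilradical $\fu$. The nilpotent variety of $(G^\nu,M^\nu)$ is $\Lambda\cap M^\nu$. Put
\[
K_\nu=\prod_{\beta}\big(\beta-\mathrm{sgn}\langle\beta,\nu\rangle\,\hbar/2\big)\prod_{\varrho}(1+\hbar/\varrho),
\]
where $\beta$ runs over the weights of $M^{1/2}$ with $\langle\beta,\nu\rangle\ne0$, and $\varrho$ over the weights of $\fu$.

Given $c\in\cH^k(G^\nu,M^\nu)$, pull it back to $\tilde M=G\times_{Q_\nu}M^{\ge0}$. On the support of this class, $\mu$ is a section of $G\times_{Q_\nu}\fu$. Multiply by the localized Euler class of this section, push forward along the proper map $\tilde M\to M$, and multiply by $(-1)^{\dim\fu+\dim(M^{1/2})^{>0}}$. This defines the Hall induction
\[
\Ind_\nu:\cH^k(G^\nu,M^\nu)\to\cH^k(G,M).
\]
The sign is chosen so that, after forgetting supports, $\Ind_\nu c$ is the symmetrization of $K_\nu c$.

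Given $c\in\cH^k(G,M)$, pull it back along $M^\nu\to M$ and $G^\nu\times\C^*\to G$, $(g,z)\mapsto g\nu(z)$. The result is a polynomial in the new equivariant parameter $u$. Divide by $K_\nu$, with each weight $\beta$ or $\varrho$ shifted by its pairing with $u\nu$, and expand at $u=\infty$. We obtain
\[
\Res_\nu c=\sum_{j\ge0}u^{k-j}c_j,\qquad c_j\in\cH^j(G^\nu,M^\nu).
\]

Both constructions apply to the pairs $(G^\nu,M^\nu)$ with the Lagrangian $(M^{1/2})^\nu$, and both are transitive. For $g\in N_G(T)$, let $g^{\tw}:\cH^*(G^\nu,M^\nu)\to\cH^*(G^{g\nu},M^{g\nu})$ be the natural map multiplied by the sign $gK_\nu/K_{g\nu}$. Then $g^{\tw}$ commutes with induction and restriction.

\begin{lem}\label{div}
If $c\in\cH^0(G,M)$, then $c_j\in\hbar\,\cH^{j-1}(G^\nu,M^\nu)$ for all $j\ge1$.
\end{lem}

\begin{proof}
By the Gysin sequence, it suffices to show that $\Res_\nu c$ is independent of $u$ once the scaling action is forgotten. Put $N=M^{>0}\oplus M^{<0}$. The function $\langle\mu,\nu\rangle$ is a nondegenerate $G^\nu$-invariant quadratic form on $N$, and it vanishes on $\Lambda$. Write $N=N_{\mathbb R}\oplus\sqrt{-1}N_{\mathbb R}$, where the form is positive definite on $N_{\mathbb R}$, and $N_{\mathbb R}\cong M^{>0}$ is stable under a maximal compact subgroup of $G^\nu$.

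An isotropic vector of $N$ vanishes as soon as its real part does. So the Thom class of $N_{\mathbb R}$, pulled back to $\Lambda$ by the real part, is a class $\vartheta$ supported on $\Lambda\cap M^\nu$. The Thom class of $N$ is the product of the Thom classes of the real and imaginary parts. On $\Lambda$ it therefore equals $\pm e(M^{>0})\,\vartheta$. Hence the pull-back of $c$ to $M^\nu$ is $\pm e(M^{>0})(\vartheta\cap c)$.

At $\hbar=0$ we have $K_\nu=\pm e(M^{>0})$, so $\Res_\nu c=\pm\vartheta\cap c$. This class has top degree, and so does not involve $u$.
\end{proof}

\begin{lem}\label{Mackey}
For cocharacters $\nu,\nu'$ of $T$,
\[
\Res_\nu\Ind_{\nu'}c=\sum_g\Ind_{g\nu'}\big(R_g\cdot\Res_\nu(g^{\tw}c)\big),\qquad
R_g=\prod_\beta\frac{\beta+\hbar/2}{\beta-\hbar/2}\prod_\varrho\frac{\varrho-\hbar}{\varrho+\hbar}.
\]
Here $g\in N_G(T)$ represents the $G^\nu$-orbits on $(G/Q_{\nu'})^\nu$. On the right, induction is taken in $G^\nu$ and restriction in $G^{g\nu'}$. The products run over the weights of $M$ and the roots of $G$ that are positive on $\nu$ and negative on $g\nu'$, shifted by $u\nu$.
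\end{lem}

\begin{proof}
Pass to maximal compact subgroups. The $\fu$-component of $\mu$ is then a section over all of $\tilde M$, so $\Ind_{\nu'}$ is defined entirely in the cohomology of manifolds with supports. Apply the localization formula for the circle $\nu$ to the push-forward.

The fixed locus in $\tilde M$ is the union over $g$ of the manifolds that define $\Ind_{g\nu'}$ in $G^\nu$. On each of them the section lies in the fixed part of the bundle. So the moving parts of $\fu$, $M$ and $T\tilde M$ contribute ordinary Euler classes, whose total is $K^G_{g\nu'}/K^{G^\nu}_{g\nu'}$. Dividing by $K^G_\nu$ gives the formula with
\[
R_g=K^G_{g\nu'}\,K_\nu^{G^{g\nu'}}\big/\big(K^G_\nu\,K^{G^\nu}_{g\nu'}\big).
\]
In this quotient, only the weights on which $\nu$ and $g\nu'$ have opposite signs survive.
\end{proof}

\subsection{Primitive cycles}

Let $\alpha\in\mathbb N^I$ with $v''=v-\alpha-a\alpha\ge0$. Choose a $T$-stable decomposition $V=V'\oplus V''\oplus V'^\vee$, where $V'$ is isotropic of dimension $\alpha$, $V'^\vee$ is isotropic and dual to it, $V''$ is their orthogonal complement, and $V'_j\subseteq V_j^+$ for $j\in\IS$. It is unique up to $G^+$. The cocharacter $\nu$ with weights $1,0,-1$ on the summands is said to have \emph{type $\alpha$}. We trivialize $\det(V_i'\oplus V_i'^\vee)$ by means of $V_i'$. Then
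\[
(G^\nu,M^\nu)=(G_\alpha,M_\alpha)\times(G(v''),M(v'')),
\]
where $G_\alpha=\prod_i\mathrm{GL}_{\alpha_i}$ and $M_\alpha$ is the representation space of the double of $\Gamma$. The nilpotent variety of $M_\alpha$ is Lusztig's. Put
\[
\bU=\textstyle\bigoplus_\alpha\bU_\alpha,\qquad \bU_\alpha=\cH^0(G_\alpha,M_\alpha).
\]
Induction makes $\bU$ an algebra and $\bH_\Xi$ a $\bU$-module. We write $f_i\in\bU_{\alpha_i}$ for the class of a point.

Put $t=\hbar/u$, and sum $\Res_\nu$ over all types $\alpha$. By Lemmas~\ref{pure} and~\ref{div}, the result has the form
\[
\Delta c=\Delta_0c+t\,\Delta_1c+O(u^{-2}),\qquad \Delta_0,\Delta_1:\bH_\Xi\to\bU\otimes\bH_\Xi .
\]
Maps $\Delta_0,\Delta_1:\bU\to\bU\otimes\bU$ are defined in the same way, using cocharacters with weights $1,0$. A cycle $c\in\bH_\Xi$ is \emph{primitive} if $\Delta_0c=1\otimes c$. We denote the space of primitive cycles by $\bP_\Xi=\bigoplus_{\xi\in\Xi}\bP(\xi)$.

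\section{A Lagrangian construction of $\hat\fk$-modules}

We now state the main results. Their proofs are given in Section~\ref{proofs}.

\subsection{The action}

For a dimension vector $v$, define a linear form $\zeta_v$ and a weight $\lambda_v$ of $\hat\fk$ by
\[
\zeta_v(\alpha_i)=(w-Cv)_i+d_i,\qquad \lambda_v(h_p)=\tfrac12\zeta_v(\gamma_p)-\tfrac14b_{pp}.
\]

\begin{thm}\label{A}
Let $\Xi$ be a class and $\theta$ its involution.
\begin{itemize}
\item[(a)] The classes $f_i$ define an isomorphism $\U(\n)\cong\bU$.
\item[(b)] The space $\bP_\Xi$ is stable under $\n^\theta$, and $\U(\n)\otimes_{\U(\n^\theta)}\bP_\Xi\to\bH_\Xi$ is an isomorphism.
\item[(c)] We have $\Delta_1\bP_\Xi\subseteq\n^\theta\otimes\bP_\Xi$. For $y\in\n^{+,\theta}$ put $E_y=-\frac12\big((y,-)\otimes1\big)\Delta_1$. Then $\bP_\Xi$ is a $\hat\fk$-module in which $x_p$ acts by induction, $y_p$ acts by $E_{y_p}$, and $h_p$ acts on $\bP(v,\chi)$ by $\lambda_v(h_p)$.
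\end{itemize}
\end{thm}

\subsection{The decomposition}

If $i$ is noncompact for $\xi=(v,\chi)$, define
\[
r_i\xi=\big(v+\zeta_v(\alpha_i)\alpha_i,\ \chi'\big),\qquad
\chi'_j=\chi_j+\ve_im_{ij}.
\]
The vertex $i$ remains noncompact, and $r_i^2=1$. The signs change by $\sigma_j\mapsto(-1)^{m_{ij}}\sigma_j$ at the fixed vertices. Call a datum \emph{extremal} if it is obtained from some $(0,\chi)$ by a sequence of these reflections.

Let $L(\xi)$ be the irreducible $\hat\fk$-module of highest weight $\lambda_v$. We grade it by placing its highest weight vector in degree $v$ and letting $x_p$ have degree $2\gamma_p$.

\begin{thm}\label{B}
The $\hat\fk$-module $\bP_\Xi$ is integrable, and
\[
\bP_\Xi\cong\bigoplus_{\xi\in\Xi\ \mathrm{extremal}}L(\xi).
\]
In particular, the class of the point $\Lambda(0)$ generates the irreducible module $L(0,\chi)$.
\end{thm}

Grade $\p$ by $\gamma+a\gamma$. Theorems~\ref{A}(b) and~\ref{B} give the following count, in which the characters of the $L(\xi)$ are given by the Weyl-Kac-Borcherds formula.

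\begin{cor}
We have $\ch\bH_\Xi=\ch\Sym(\p)\cdot\sum_{\xi\in\Xi\ \mathrm{extremal}}\ch L(\xi)$. The number of Lagrangian components of $\Lambda(v)$ is the sum of $\dim\bH(v,\chi)$ over all $\chi$ supported on $\{i\in\IO\mid v_i>0\}$.
\end{cor}

\subsection{Finite type}

Let $\Gamma$ be of type $ADE$, and let $\rho_\fk$ be the half sum of the positive roots of $\fk$. We regard $\zeta_v$ as a weight of $\h$ by $\zeta_v(h_i)=\zeta_v(\alpha_i)$.

\begin{thm}\label{F}
Let $\h^\theta$ act on $\bP(v,\chi)$ by $\frac12(\zeta_v-\rho_\fk)$. Then $\bP_\Xi$ is a finite-dimensional $\fk$-module.

For each $\sigma$ there is an integral weight $\lambda^0$ of $\fk$ with the following property. If a dominant weight of $\fk$ differs from $\lambda^0$ by the restriction of an integral weight of $\g$, then its irreducible module occurs in $\bP_\Xi$ for some $w$ and some $\Xi$ with signs $\sigma$. Consequently $\U(\fk)$ embeds in $\prod_{w,\Xi}\End(\bP_\Xi)$.
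\end{thm}

\begin{ex}
(1). In type $A_{n-1}$ with $a=1$ and all vertices noncompact, $\fk$ is conjugate to the subalgebra in~\cite{Li20}. Other signs give $\mathfrak{sl}_n\cap(\mathfrak{gl}_k\oplus\mathfrak{gl}_{n-k})$ for every $k$.

(2). Take one symplectic vertex and $w$ odd. Then $\fk=\mathfrak{sl}_2$, and $\bH_\Xi$ is irreducible of dimension $(w+1)/2$. This is the parity for which the two-step isotropic flag variety is empty.

(3). Take $D_4$ with $a=1$, symplectic center, $w=0$ and $v=(2,2,2,2)$. A direct calculation gives fifteen Lagrangian components, forming five $G$-orbits. For $\chi=0$ we have $\fk=\mathfrak{sl}_2^{\oplus4}$ and $\dim L(0,0)=2$. In degree $v$, the space $\Sym(\p)$ accounts for four dimensions and $L(0,0)$ for the fifth.
\end{ex}

\section{Proof of Theorems~\ref{A}, \ref{B} and~\ref{F}}\label{proofs}

The proof has three steps. We first compute how $\Delta$ interacts with induction. We then study planes of cocharacters, which yields Theorem~\ref{A}. Finally we count components at a single vertex, which yields the decomposition.

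\subsection{First-order formulas}

Let $\nu$ have type $\alpha_i$. The Levi pairs of $\nu$ and $-\nu$ coincide, and $-\nu$ is conjugate to a cocharacter of type $\alpha_{ai}$. The resulting identification is
\begin{equation}\label{flip}
f_i\otimes c\mapsto\sigma_if_{ai}\otimes c .
\end{equation}
Indeed, for $ai\ne i$ nothing changes. For $i\in\IO$ the trivialization of $\det(V_i'\oplus V_i'^\vee)$ changes sign. For $i\in\IS$ we must exchange $V'_i$ and $V_i'^\vee$, which multiplies the product of the nonzero weights of $M^{1/2}$ by $(-1)^{n_i}$.

For $x\in\tilde\n$, define three commuting actions on $\bU\otimes\bH_\Xi$. Let $x^{(1)}$ be left multiplication by $x$ on $\bU$, let $x^{(2)}=1\otimes x$, and let $x^{(3)}$ be right multiplication by $-\theta x$ on $\bU$. We use the corresponding superscripts for tensors. On $\bU_\alpha\otimes\bH(v,\chi)$ put
\[
A_\gamma=-(\gamma,\alpha),\qquad B_\gamma=\textstyle\sum_i\gamma_i\big((w-Cv)_i-\ve_i\big).
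\]
Finally, put $\kappa(\gamma)=\frac14\sum_i\gamma_i(\alpha_i,\alpha_{ai})-\frac14(\gamma,a\gamma)$.

\begin{lem}\label{first}
For $x\in\tilde\n$ of degree $\gamma$ and $c\in\bH_\Xi$, we have $\Delta(xc)=(D_x+tD'_x)\Delta c+O(u^{-2})$, where $D_x=x^{(1)}+x^{(2)}+x^{(3)}$ and
\[
D'_x=x^{(2)}A_\gamma+x^{(3)}\big(B_\gamma+\tfrac12A_\gamma+\kappa(\gamma)\big)-\delta(x)^{(12)}-\delta(x)^{(23)}-\tfrac12\delta(x)^{(13)}.
\]
The same holds for $c\in\bU$, with all terms involving the third action omitted.
\end{lem}

\begin{proof}
Let $x=f_i$. Apply Lemma~\ref{Mackey} with $\nu$ of type $\alpha$ and $\nu'$ of type $\alpha_i$. Then $G/Q_{\nu'}$ is the variety of isotropic lines $\ell\subseteq V_i$. The weights of $M$ that are negative on $g\nu'$ are those of $\Hom(\ell,S_i)$. The negative roots are those of $\Hom(\ell,\ell^\perp/\ell)$, together with that of $\ell^{-2}$ if $i\in\IS$; here $\ell^\perp=V_i$ if $ai\ne i$.

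Modulo $u^{-2}$, a weight of $M$ with pairing $k>0$ against $\nu$ contributes $1+t/k$ to $R_g$, and such a root contributes $1-2t/k$. There are three orbits of fixed lines.
\begin{itemize}
\item If $\ell\subseteq V'$, then $R_g=1$. We get $f_i^{(1)}$.
\item If $\ell\subseteq V''$, only $V'$ contributes, with $k=1$, and $R_g=1-t(\alpha_i,\alpha)$. We get $f_i^{(2)}(1+tA_{\alpha_i})$.
\item If $\ell\subseteq V'^\vee$, then $\ell$ is dual to a quotient of $V'_{ai}$. Induction is right multiplication by $f_{ai}$, and (\ref{flip}) gives the sign $\sigma_i$. The spaces $V''$ and $W$ contribute with $k=1$, while $V'$ and $\ell^{-2}$ contribute with $k=2$. So
\[
R_g=1+t\big((w-Cv'')_i-\ve_i-\tfrac12(\alpha_i,\alpha-\alpha_{ai})\big).
\]
We get $f_i^{(3)}\big(1+t(B_{\alpha_i}+\frac12A_{\alpha_i})\big)$.
\end{itemize}
For $c\in\bU$ only the first two orbits occur. This proves the lemma for $x=f_i$.

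It remains to check that $D'_{[x,x']}=[D_x,D'_{x'}]-[D_{x'},D'_x]$. For $x$ of degree $\gamma$, the nonzero commutators with $A$ and $B$ are
\[
[x^{(1)},A_\eta]=(\eta,\gamma)x^{(1)},\quad [x^{(3)},A_\eta]=(\eta,a\gamma)x^{(3)},\quad [x^{(2)},B_\eta]=(\eta,\gamma+a\gamma)x^{(2)}.
\]
They produce $(\gamma,\gamma')(x\otimes x'-x'\otimes x)$ in the positions $(12)$, $(23)$, $(13)$, with coefficients $1,1,\frac12$. They also produce $-\frac12(\gamma,a\gamma')[x,x']^{(3)}$. The former terms match (\ref{delta}). The latter matches $\kappa(\gamma+\gamma')=\kappa(\gamma)+\kappa(\gamma')-\frac12(\gamma,a\gamma')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}(a)]
By Lemma~\ref{first}, $\Delta_0$ makes the subalgebra generated by the $f_i$ a quotient Hopf algebra of $\U(\tilde\n)$. It is therefore $\U(\tilde\n/\mathfrak j)$ for a graded ideal $\mathfrak j$ containing no $f_i$. Moreover, for $x\in\tilde\n$,
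\begin{equation}\label{GL}
\Delta_0x=x\otimes1+1\otimes x,\qquad\Delta_1x=-\delta(x).
\end{equation}
If $x\in\mathfrak j$, then $\delta(x)$ vanishes in $\bU\otimes\bU$, so $[e_i,x]\in\mathfrak j$ by Section~\ref{cob}. Hence $\mathfrak j$ lies in the ideal that defines $\g$, and $\tilde\n/\mathfrak j$ surjects onto $\n$. On the other hand, Lusztig's variety is Lagrangian and has $\dim\U(\n)_\alpha$ components~\cite{Lu91,KS97}. Comparing dimensions proves (a).
\end{proof}

Let $\tau$ be the anti-automorphism of $\bU$ with $\tau(f_i)=\sigma_if_{ai}$. It equals $-\theta$ on $\n$. For $\nu$ of any type $\alpha$, passing from $\nu$ to $-\nu$ acts on $\bU_\alpha\otimes\bH_\Xi$ by $\tau\otimes1$. This follows from (\ref{flip}), since monomials in the $f_i$ are induced from a torus and the passage reverses the order of the factors.

The passage also replaces $u$ by $-u$, and $K_{-\nu}/K_\nu=1+O(u^{-1})$. Therefore
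\begin{equation}\label{sym}
(\tau\otimes1)\Delta_0=\Delta_0,\qquad(\tau\otimes1)\Delta_1c=-\Delta_1c\quad(c\in\bP_\Xi).
\end{equation}

\subsection{Analysis in rank two}

\begin{lem}\label{two}
The coaction $\Delta_0$ is coassociative. We have $\Delta_1\bP_\Xi\subseteq\n^\theta\otimes\bP_\Xi$, and $y\mapsto E_y$ is a homomorphism of Lie algebras.
\end{lem}

\begin{proof}
Split the isotropic space $V'$ into two summands of nonzero dimensions $\alpha,\alpha'$, with cocharacters $\nu_1,\nu_2$. Pull $c\in\bH_\Xi$ back to their common fixed space, with parameters $u_1,u_2$. Divide by $K_\nu$, for $\nu$ in a chamber of the plane that they span.

Let $\phi_k(u_1,u_2)$ be the component of the result with coefficients in $\cH^k$. It is a homogeneous rational function of degree $-k$, with poles only on the lines $u_1=0$, $u_2=0$ and $u_1=\pm u_2$. Changing the chamber multiplies the result by a factor that is $1$ modulo $\hbar$. So the first nonzero $\phi_k$ does not depend on the chamber.

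Fix one of the four lines and an adjacent chamber. Let $u$ be a coordinate along the line and $u'$ a transverse one. By transitivity, the expansion for $|u|\gg|u'|$ is obtained by applying a second restriction to $\Res_\nu c=\sum_ju^{-j}c_j$, where $\nu$ lies on the line. The class $c_j$ contributes a multiple of $u^{-j}u'^{\,j-k}$ to $\phi_k$.

For $k=0$ there are no poles, so $\phi_0$ is constant. Comparing the lines $u_2=0$ and $u_1=u_2$ gives coassociativity.

Now let $c$ be primitive. Then $c_0=0$ on every line, so $\phi_0=0$ and $\phi_k$ has poles of order at most $k-1$. Thus $\phi_1$ is regular of degree $-1$, and hence zero. Its leading terms on the lines $u_2=0$ and $u_1=u_2$ are the $(\alpha,\alpha')$-components of $\hbar(1\otimes\Delta_0)\Delta_1c$ and $\hbar(\Delta_0\otimes1)\Delta_1c$. By Lemma~\ref{pure}, $\Delta_1c\in\n\otimes\bP_\Xi$. By (\ref{sym}), it lies in $\n^\theta\otimes\bP_\Xi$.

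Write $\Delta_1c=-2\sum_bx^b\otimes E_bc$, for dual bases $x^b$ of $\n^\theta$ and $y^b$ of $\n^{+,\theta}$, with $E_b=E_{y^b}$. Sum $\phi_2$ over all $\alpha,\alpha'$. It has simple poles, and after division by $\hbar^2$ its polar parts are as follows:
\begin{align*}
u_2=0:&\quad Y_1/u_1u_2, & Y_1&=4\textstyle\sum x^b\otimes x^{b'}\otimes E_{b'}E_bc,\\
u_1=0:&\quad Y_2/u_1u_2, & Y_2&=4\textstyle\sum x^b\otimes x^{b'}\otimes E_bE_{b'}c,\\
u_1=u_2:&\quad Y_3/u_2(u_1-u_2), & Y_3&=2\textstyle\sum\delta(x^b)\otimes E_bc,\\
u_1=-u_2:&\quad Y_4/u_2(u_1+u_2), & Y_4&=(1\otimes\theta\otimes1)Y_3 .
\end{align*}
The third line uses (\ref{GL}). The fourth follows from the third by passing from $\nu_2$ to $-\nu_2$, which replaces $u_2$ by $-u_2$ and applies $\tau=-\theta$ to the second factor.

Put $u_2=1$. The residue theorem gives $Y_1=Y_2+Y_3+Y_4$. Pairing with $y^b\otimes y^{b'}$ yields $[E_{b'},E_b]=E_{[y^{b'},y^b]}$.
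\end{proof}

\subsection{The defining relations}

\begin{proof}[Proof of Theorem~\ref{A}(b)]
For primitive $c$ and $x\in\n$, Lemma~\ref{first} gives
\[
\Delta_0(xc)=(x-\theta x)\otimes c+1\otimes xc .
\]
So $\n^\theta$ preserves $\bP_\Xi$.

Identify $\bU$ with $\Sym(\n)$ as a coalgebra by symmetrization. Let $\partial$ be the component of $\Delta_0$ in $\n\otimes\bH_\Xi$. By (\ref{sym}) it takes values in $\p\otimes\bH_\Xi$. By coassociativity, $\partial^k$ takes values in $\Sym^k(\p)\otimes\bH_\Xi$, and $\Delta_0=\sum_k\partial^k/k!$. Hence $\ker\partial=\bP_\Xi$, the spaces $\ker\partial^{k+1}$ exhaust $\bH_\Xi$, and $\partial^k/k!$ embeds $\ker\partial^{k+1}/\ker\partial^k$ in $\Sym^k(\p)\otimes\bP_\Xi$.

For $z_1,\dots,z_k\in\p$ and primitive $c$, Lemma~\ref{first} shows that $z_1\cdots z_kc$ lies in $\ker\partial^{k+1}$ and maps to $2^kz_1\cdots z_k\otimes c$. So $\Sym(\p)\otimes\bP_\Xi\to\bH_\Xi$ is bijective. Now (b) follows from the PBW theorem.
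\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}(c)]
The relations among the $x_p$ hold by (b), and those among the $y_p$ by Lemma~\ref{two}. The relations involving $h_p$ follow from $\lambda_{v+2\gamma_q}(h_p)=\lambda_v(h_p)-b_{pq}$. It remains to compute $[y_p,x_q]$.

Let $c\in\bP(v,\chi)$, and let $x=x_q=\sum_\gamma x^\gamma$ be the decomposition into root spaces. Then $\theta x^\gamma=x^{a\gamma}$. The tensor $\delta(x)$ is fixed by $\theta\otimes\theta$, and by (\ref{orth}) it has no component in $\n^\theta\otimes\n^\theta$. So $\delta(x)$ is a skew element of $\p\otimes\p$. It follows that $\delta(x)^{(12)}$ and $\delta(x)^{(23)}$ cancel on $1\otimes c$, while $\delta(x)^{(13)}$ is given by multiplication. By Section~\ref{cob},
\[
D'_x(1\otimes c)=-\sum_\gamma x^\gamma\otimes\big(B_\gamma+\kappa(\gamma)+\tfrac12\hgt\gamma-\tfrac14(\gamma,\gamma)\big)c .
\]
We have $(\gamma,\gamma)+(\gamma,a\gamma)=2b_{qq}$. By the definition of $d_i$, the bracket equals $\zeta_v(\gamma_q)-\frac12b_{qq}=2\lambda_v(h_q)$. Thus
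\[
\Delta_1(x_qc)=(\ad x_q\otimes1+1\otimes x_q)\Delta_1c-2\lambda_v(h_q)\,x_q\otimes c .
\]
Pair with $-\frac12y_p$ and use (\ref{orth}). This gives $[E_{y_p},x_q]c=\delta_{pq}\lambda_v(h_q)c$, as required.
\end{proof}

\subsection{Analysis at one vertex}

Fix $i$ and put $J=\{i,ai\}$. Let $\n_J$ be the span of $f_i$ and $f_{ai}$. Let $\bP^J$ consist of the cycles for which the components of $\Delta_0$ vanish for all nonzero $\alpha$ supported on $J$. The proof of Theorem~\ref{A} applies unchanged if only such $\alpha$ are used. It gives
\begin{equation}\label{J}
\bH_\Xi\cong\Sym(\p\cap\n_J)\otimes\bP^J_\Xi,\qquad \bH_\Xi/\n_J\bH_\Xi\cong\bP^J_\Xi/\n_J^\theta\bP^J_\Xi .
\end{equation}
If $i$ is noncompact, then $\n_J^\theta=0$. Otherwise $\bP^J_\Xi$ is an $\mathfrak{sl}_2$-module, with lowering operator spanning $\n_J^\theta$. In that case we define $r_i\xi$ by replacing $v_i=v_{ai}$ with $n_i-\ve_i-v_i$ and keeping $\chi$.

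For $x\in\Lambda$ put $X_i=x_ix_i^*\in\End(S_i)$. Since $x_i^*x_i=0$, we have $X_i^2=0$.

\begin{lem}\label{one}
\begin{itemize}
\item[(a)] We have $\dim\bP^J(\xi)=\dim\bP^J(r_i\xi)$.
\item[(b)] Suppose that $i$ is not noncompact, or that $\zeta_v(\alpha_i)\ge0$. Then every cycle in $\bH(\xi)$ supported on $\{\rk X_i<v_i\}$ lies in $\n_J\bH_\Xi$.
\end{itemize}
\end{lem}

\begin{proof}
Fix the $v_j$ for $j\notin J$, and write $k=v_i$ and $n=n_i$. Let $\Lambda_s\subseteq\Lambda$ be the locus where $\rk X_i=s$. Let $b(s,\chi)$ be the dimension of the space of invariant twisted Lagrangian cycles on $\Lambda_s$ when $k=s$. It vanishes for $s>n/2$.

By the first fundamental theorem of invariant theory, the conditions defining $\Lambda$, other than $x_i^*x_i=0$, involve $x_i$ and $x_i^*$ only through $X_i$. So $\Lambda_s$ is a fiber bundle over a base that does not depend on $k\ge s$. As in~\cite{KP82}, a complement to $\ker X_i$ splits off an $s$-dimensional summand of $V_i$. The fiber is then
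\[
G_i(k)\times_{G_i(k-s)}Z .
\]
Here $G_i(k)$ is the gauge group at $i$. The variety $Z$ consists of the pairs $(x_i,x_i^*)$ with both compositions zero, between a space $V'$ of dimension $k-s$ and the space $S'=\ker X_i/\mathrm{im}\,X_i$ of dimension $n-2s$.

The number $\dim\Lambda_s-\frac12\dim M$ is the sum of the same number for $k=s$ and the corresponding number for $Z$, and likewise for individual components. Both summands are $\le0$. So the Lagrangian cycles on $\Lambda_s$ are the Lagrangian cycles for $k=s$, with coefficients in the local system of Lagrangian cycles on $Z$.

If $ai\ne i$, then $Z$ is the union of the conormal varieties of the rank strata in $\Hom(V',S')$. It has $\min(k-s,n-2s)+1$ components, and there is no monodromy.

If $ai=i$, let $o$ and $o'$ be the dimensions of the orthogonal and of the symplectic space among $V',S'$. The maps of rank $r$ in $Z$ form a set of dimension $\frac12oo'-\frac12(o-2r)(o'-2r)$. Hence the Lagrangian cycles on $Z$ form the following representation of $\mathrm O_o$:
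\[
\begin{cases}
1\oplus\det&\text{if $o$ is even and }0<o\le o',\\
1&\text{if $o=0$ or }o>o',\\
0&\text{if $o$ is odd and }o<o'.
\end{cases}
\]
For $i\in\IO$ we take the isotypic part prescribed by $\chi_i$. For $i\in\IS$ the group $\mathrm O_o$ acts on $S'$, and $\det S'=\det S_i$. So the summand $\det$ replaces $\chi$ by $\chi'$. When $S'=0$ this local system is trivial, and therefore $b(n/2,\chi)=b(n/2,\chi')$.

By (\ref{J}), $\dim\bP^J(\xi)$ equals $\dim\bH(\xi)$ if $i$ is compact. Otherwise it equals $\dim\bH(v,\chi)-\dim\bH(v-\alpha_i-\alpha_{ai},\chi)$. Summing over $s$, we obtain
\[
\dim\bP^J(\xi)=
\begin{cases}
\sum_{s\le k\le n-s}b(s,\chi)&\text{if }ai\ne i,\\
\sum_{s\le k\le n-\ve_i-s,\ s\equiv k\ (2)}b(s,\chi)&\text{if $i$ is compact},\\
b(k,\chi)&\text{if $i$ is noncompact and }k\le n/2,\\
b(n+d_i-k,\chi')&\text{if $i$ is noncompact and }k>n/2 .
\end{cases}
\]
This proves (a).

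The cycles in (b) form a subspace of codimension $b(k,\chi)$ in $\bH(\xi)$. It contains the part of $\n_J\bH_\Xi$ of degree $\xi$, because $x_i$ or $x_{ai}$ kills a line at every point in the support of an induced cycle. By (\ref{J}), it remains to see that $\bP^J_\Xi/\n_J^\theta\bP^J_\Xi$ has dimension $b(k,\chi)$ in degree $\xi$.

For noncompact $i$, the hypothesis says $k\le n/2$, and this is the third formula. Otherwise, for fixed $v_j$ with $j\notin J$, the $\mathfrak{sl}_2$-module is finite-dimensional. The dimension of its coinvariants is then the positive part of the difference of consecutive weight multiplicities. By the first two formulas this is $b(k,\chi)$.
\end{proof}

\begin{lem}\label{refl}
We have $\dim\bP(\xi)=\dim\bP(r_i\xi)$ for every $i$. If $i$ is noncompact, then $r_i$ takes $\ch L(\xi)$ to $\ch L(r_i\xi)$, and the two highest weights agree under an isomorphism of the algebras $\hat\fk$.
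\end{lem}

\begin{proof}
Let $\n'$ be the sum of the root spaces of $\n$ outside $\n_J$. By (\ref{J}) and Theorem~\ref{A}(b),
\[
\ch\bP^J_\Xi=\ch\bP_\Xi\cdot\ch\Sym(\p\cap\n').
\]
Let $\tilde s_i$ be the Tits lift of the simple reflection $s_i$. Put $\varphi=\tilde s_i$ if $i$ is fixed, and $\varphi=\tilde s_i\cdot\theta\tilde s_i\theta$ otherwise. Then $\varphi$ preserves $\n'$, and acts on degrees by the linear part of $r_i$.

If $i$ is not noncompact, $\varphi$ commutes with $\theta$. If $i$ is noncompact, then $\varphi\theta\varphi^{-1}$ sends $f_j$ to $(-1)^{m_{ij}}\theta f_j$. After composing $\varphi$ with a torus element of order two, this is the involution of $r_i\xi$. In all cases $\varphi$ matches the spaces $\p\cap\n'$ of $\xi$ and $r_i\xi$. So the first claim follows from Lemma~\ref{one}(a).

For noncompact $i$ we have $\n^\theta\subseteq\n'$. Hence $\varphi$ identifies the two algebras $\n^\theta$ isometrically, and takes $\gamma_p$ to $s_i\gamma_p$. If $r_i\xi=(v',\chi')$, then $\zeta_{v'}(s_i\gamma)=\zeta_v(\gamma)$. The second claim follows.
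\end{proof}

\subsection{Integrability and irreducible summands}

\begin{proof}[Proof of Theorem~\ref{B}]
\emph{Integrability.} The $y_p$ lower degrees, and so act locally nilpotently. Let $p$ be real. An $a$-invariant vector $\gamma\ge0$ with $(\gamma,\gamma)>0$ has $(\gamma,\alpha_i)>0$ for some $i$, so the linear part of $r_i$ lowers its height. Hence some product of these linear parts takes $\gamma_p$ to a vector $\gamma'$ with a negative entry. The corresponding product of the $r_i$ takes $v+2N\gamma_p$ to $2N\gamma'$ plus a vector independent of $N$. By Lemma~\ref{refl}, $\bP(v+2N\gamma_p,\chi)=0$ for $N\gg0$. So $x_p$ acts locally nilpotently.

\emph{Positivity.} Let $p$ be imaginary. Then $\gamma_p$ is not supported on $\IS$, since a root supported there is simple. Hence $\zeta_0(\gamma_p)>0$ and $\lambda_0(h_p)>0$. By Lemma~\ref{refl}, $\lambda_v(h_p)>0$ for all extremal $(v,\chi)$. By Lemma~\ref{irr}, an integrable highest weight module generated in an extremal degree is therefore irreducible.

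\emph{Multiplicities.} Let $m(\xi)$ be the composition multiplicity of $L(\xi)$ in the graded module $\bP_\Xi$, so that $\ch\bP_\Xi=\sum_\xi m(\xi)\ch L(\xi)$. If $i$ is noncompact, every $\gamma_p$ involves a vertex other than $i$. Such an expansion is thus unique, by induction on $\sum_{j\ne i}v_j$. Lemma~\ref{refl} then gives $m(r_i\xi)=m(\xi)$. Clearly $m(0,\chi)=1$, so $m(\xi)=1$ for all extremal $\xi$.

Suppose that $m(\xi)\ne0$ for some non-extremal $\xi=(v,\chi)$. Choose one with $|v|=\sum v_i$ minimal over all classes. Then $v\ne0$, and minimality gives $\zeta_v(\alpha_i)\ge0$ for all noncompact $i$.

Every $x\in\Lambda(v)$ lies in $M^{>0}$ for some cocharacter. A vector of maximal weight in $V$, say in $V_i$, is killed by $x_i$, so $\rk X_i<v_i$. Thus every $G$-orbit of components of $\Lambda(v)$ lies in one of the closed sets $\{\rk X_i<v_i\}$. By Lemma~\ref{one}(b), $\bH(\xi)\subseteq\n\bH_\Xi$. By Theorem~\ref{A}(b), $\bP(\xi)\subseteq\n^\theta\bP_\Xi$.

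So $\bP(\xi)$ lies in the submodule generated by the degrees $v'$ with $|v'|<|v|$. This submodule has a finite filtration by highest weight modules generated in such degrees. By minimality these degrees are extremal, so the layers are irreducible. Hence $L(\xi)$ is not a composition factor, which is a contradiction.

\emph{Semisimplicity.} Consider a graded integrable extension of $L(v,\chi)$ by $L(v',\chi)$, with both data extremal. If $|v|\le|v'|$, a lift of the highest weight vector of $L(v,\chi)$ is singular. It generates an irreducible submodule, so the extension splits. If $|v|>|v'|$, apply this argument to the graded dual, twisted by the anti-involution $x_p\leftrightarrow y_p$.

The submodule of $\bP_\Xi$ generated by the degrees with $|v|\le N$ has finite length, and is therefore semisimple. The module $\bP_\Xi$ is the union of these submodules. This completes the proof.
\end{proof}

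\begin{proof}[Proof of Theorem~\ref{F}]
The value of $\rho_\fk$ on the image of $h_p$ is $\frac12b_{pp}$. So the stated action of $\h^\theta$ is compatible with Theorem~\ref{A}(c), and we obtain a $\fk$-module. For extremal data, $\zeta_v$ lies in the Weyl group orbit of $w+d$. There are thus finitely many of them, and $\bP_\Xi$ is finite-dimensional.

Given $\sigma$, let $w^0_i$ be $1$ at the compact vertices of $\IS$ and $0$ elsewhere. Choose $\chi^0$ so that $(0,\chi^0)$ has signs $\sigma$ for the framing $w^0$. Put $\lambda^0=\frac12(w^0+d-\rho_\fk)$, which is integral by the first part.

Let $\lambda$ be dominant and in the stated coset. Then $2\lambda+\rho_\fk=w'+d$ on $\h^\theta$, where $w'\in\Z^I$ is $a$-invariant and $w'\equiv w^0\pmod 2$ at the fixed vertices. The formulas for $\sigma$, $\zeta$ and $r_i$ make sense for the framing $w'$, although it may have negative entries.

Starting from $(0,\chi^0)$, apply $r_i$ as long as $\zeta(\alpha_i)<0$ for some noncompact $i$. Since the Weyl group is finite, the process ends at some datum $(v',\chi')$. Put $w=w'-Cv'$, so that the final value of $\zeta$ is $w+d$. The entries of $w$ on $\IO$ are even.

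At a noncompact vertex we have $w_i+d_i\ge0$, and hence $w_i\ge0$. At any other vertex, $\bar\alpha_i$ is a simple root of the transported algebra $\fk$. Dominance then gives $w_i+d_i\ge\frac12(\bar\alpha_i,\bar\alpha_i)\ge d_i$. So $w$ is a genuine framing.

Replacing $(w',v)$ by $(w,v-v')$ changes neither $\zeta$ nor $\sigma$. Reversing the sequence of reflections therefore shows that $(-v',\chi^0)$ is extremal for $w$. It has signs $\sigma$ and highest weight $\lambda$, and Theorem~\ref{B} applies.

Finally, the weights in the coset that lie arbitrarily deep in the dominant chamber are Zariski dense. So no nonzero element of $\U(\fk)$ annihilates all the corresponding modules.
\end{proof}

\begin{thebibliography}{BDIKP}

\bibitem[B88]{B88} R. Borcherds, \emph{Generalized Kac-Moody algebras}, J. Algebra \textbf{115} (1988), 501--512.

\bibitem[B91]{B91} R. Borcherds, \emph{Central extensions of generalized Kac-Moody algebras}, J. Algebra \textbf{140} (1991), 330--335.

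\bibitem[Bu23]{Bu23} C. Bu, \emph{Enumerative invariants in self-dual categories. II. Homological invariants}, preprint, 2023.

\bibitem[BDIKP]{BDIKP} C. Bu, B. Davison, A. Ib\'a\~nez N\'u\~nez, T. Kinjo and T. P\u{a}durariu, \emph{Cohomology of symmetric stacks}, arXiv:2502.04253.

\bibitem[DL25]{DL25} S. DeHority and A. Latyntsev, \emph{Orthosymplectic modules of cohomological Hall algebras}, arXiv:2501.06643.

\bibitem[DM19]{DM19} Z. Dong and H. Ma, \emph{Equivariant homology theory and twisted Yangian}, arXiv:1911.07043.

\bibitem[H24a]{H24a} L. Hennecart, \emph{Cohomological integrality for symmetric quotient stacks}, arXiv:2408.15786.

\bibitem[H24b]{H24b} L. Hennecart, \emph{On geometric realizations of the unipotent enveloping algebra of a quiver}, Adv. Math. \textbf{441} (2024).

\bibitem[K90]{K90} V. Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

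\bibitem[KS97]{KS97} M. Kashiwara and Y. Saito, \emph{Geometric construction of crystal bases}, Duke Math. J. \textbf{89} (1997), 9--36.

\bibitem[KP82]{KP82} H. Kraft and C. Procesi, \emph{On the geometry of conjugacy classes in classical groups}, Comment. Math. Helv. \textbf{57} (1982), 539--602.

\bibitem[Li19]{Li19} Y. Li, \emph{Quiver varieties and symmetric pairs}, Represent. Theory \textbf{23} (2019), 1--56.

\bibitem[Li20]{Li20} Y. Li, \emph{Quasi-split symmetric pairs of $\U(\mathfrak{sl}_n)$ and Steinberg varieties of classical type}, arXiv preprint, 2020.

\bibitem[LSX26]{LSX26} L. Luo, C. Su and Z. Xu, \emph{Affine $\imath$quantum groups and Steinberg varieties of type C, II}, arXiv:2605.09589.

\bibitem[Lu91]{Lu91} G. Lusztig, \emph{Quivers, perverse sheaves, and quantized enveloping algebras}, J. Amer. Math. Soc. \textbf{4} (1991), 365--421.

\bibitem[MO19]{MO19} D. Maulik and A. Okounkov, \emph{Quantum groups and quantum cohomology}, Ast\'erisque \textbf{408} (2019).

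\bibitem[N98]{N98} H. Nakajima, \emph{Quiver varieties and Kac-Moody algebras}, Duke Math. J. \textbf{91} (1998), 515--560.

\bibitem[N25]{N25} H. Nakajima, \emph{Instantons on ALE spaces for classical groups, involutions on quiver varieties, and quantum symmetric pairs}, arXiv:2510.13007.

\bibitem[OT23]{OT23} J. Oh and R. Thomas, \emph{Counting sheaves on Calabi-Yau 4-folds, I}, Duke Math. J. \textbf{172} (2023), 1333--1409.

\bibitem[SY26]{SY26} C. Su and Y. Yang, \emph{Twisted Yangians and Steinberg varieties of type C}, arXiv:2603.28084.

\bibitem[Y20]{Y20} M. Young, \emph{Representations of cohomological Hall algebras and Donaldson-Thomas theory with classical structure groups}, Comm. Math. Phys. \textbf{380} (2020), 273--322.

\end{thebibliography}
\end{document}
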